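\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\kd}{\mathfrak{d}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kF}{\mathfrak{F}}
\newcommand{\kA}{\mathfrak{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
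\newcommand{\bn}{\boldsymbol{\nu}}
\newcommand{\bv}{\mathbf{v}}
\renewcommand{\epsilon}{\varepsilon}

\title[Zeros of Rankin--Selberg $L$-functions in the universal family]{A Carlson-type density theorem for Rankin--Selberg $L$-functions in the universal family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kF_n(Q)$ be the universal family of cuspidal representations of $\GL_n$ over a number field, truncated at analytic conductor $Q$, and fix a cuspidal representation $\pi'$ of $\GL_{n'}$. We count the zeros of bounded height and real part at least $\sigma$ in the family $\{L(s,\pi\times\pi')\colon\pi\in\kF_n(Q)\}$. Unconditionally, and for all $\frac12\le\sigma\le1$, their number is
\begin{enumerate}
\item[(i)] $O(|\kF_n(Q)|^{4\sigma(1-\sigma)+\epsilon})$ if $n'\le4$, and
\item[(ii)] $O(|\kF_n(Q)|^{1-\frac9{10}(2\sigma-1)^2+\epsilon})$ if $n'\le n+2$.
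\end{enumerate}
The proofs rest on a new large sieve inequality for $\kF_n(Q)$. The method also gives the Lindel\"of hypothesis in mean square for $L(\frac12,\pi\times\pi')$ when $n'\le n+2$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Fix a number field $F$ of degree $d$, with ad\`ele ring $\A$. Write $\kF_n$ for the set of unitary cuspidal automorphic representations of $\GL_n(\A)$ whose central character is trivial on $\R_{>0}$. Let $C(\pi)$ be the analytic conductor of $\pi$, and put $\kF_n(Q)=\{\pi\in\kF_n\colon C(\pi)\le Q\}$. This \emph{universal family} has $Q^{n+1+o(1)}$ members. Indeed, Brumley and Mili\'cevi\'c \cite{BM} showed that $\gg Q^{n+1}$ of them are spherical at infinity, and the upper bound is the case $N=1$ of Theorem \ref{thm:sieve} below. For $\pi\in\kF_n$ and $\pi'\in\kF_{n'}$, let
\[
N_{\pi\times\pi'}(\sigma,T)=|\{\rho=\beta+i\gamma\colon L(\rho,\pi\times\pi')=0,\ \beta\ge\sigma,\ |\gamma|\le T\}|,
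\]
with zeros counted by multiplicity. When $\pi'$ and $T$ are fixed, the trivial bound for the sum of $N_{\pi\times\pi'}(\sigma,T)$ over $\kF_n(Q)$ is $Q^{n+1+\epsilon}$.

Following work of Brumley, Thorner, and Zaman \cite{BTZ,TZ}, Humphries and Thorner \cite[Theorem 1.1]{HT} obtained the first unconditional density estimate for such families with $n$ and $n'$ arbitrary. For $\mathcal S\subseteq\kF_n(Q)$, it reads
\begin{equation}\label{eqn:HT}
\sum_{\pi\in\mathcal S}N_{\pi\times\pi'}(\sigma,T)\ll\big(|\mathcal S|^4(C(\pi')QT^d)^{6.15\max\{n^2,nn'\}}\big)^{1-\sigma+\epsilon}.
\end{equation}
Pascadi and Thorner \cite{PT} sharpened this to
\begin{equation}\label{eqn:PT}
\sum_{\pi\in\mathcal S}N_{\pi\times\pi'}(\sigma,T)\ll\big(|\mathcal S|^4C(\pi')^nQ^{2n+n'}T^{dn(n+n')+4}\big)^{\frac{1-\sigma}{3-2\sigma}+\epsilon}.
\end{equation}
For the universal family, \eqref{eqn:PT} beats the trivial bound in the $Q$-aspect only when
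\begin{equation}\label{eqn:PTrange}
\sigma>1-\frac{n+1}{4n+n'+2},
\end{equation}
which forces $\sigma>\frac34$ once $n'\ge2$. Closer to the critical line, Blomer and Thorner \cite{BT} used the Kuznetsov formula to save $Q^{B(\sigma-1/2)}$ for any $B<1$. Their results concern standard $L$-functions over $\Q$ in families of a single level.

We prove estimates for the universal family that extend to the critical line. The first has the exponent $4\sigma(1-\sigma)$ of Carlson's theorem \cite{Carlson} for the Riemann zeta function.

\begin{theorem}\label{thm:main}
Let $n,n'\ge1$, $\pi'\in\kF_{n'}$, $Q,T\ge1$, and $\epsilon>0$. Put $Q_T=QT^{nd}$. If $\frac12\le\sigma\le1$, then
\[
\sum_{\pi\in\kF_n(Q)}N_{\pi\times\pi'}(\sigma,T)\ll_{F,n,n',\epsilon}(Q_TC(\pi'))^{\epsilon}\,Q_T^{4\sigma(1-\sigma)(n+1)}\big(1+Q_T^{n'-4}C(\pi')^n\big)^{1-\sigma}.
\]
\end{theorem}

In particular, if $n'\le4$ and $\pi'$ and $T$ are fixed, then
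\[
\sum_{\pi\in\kF_n(Q)}N_{\pi\times\pi'}(\sigma,T)\ll|\kF_n(Q)|^{4\sigma(1-\sigma)+\epsilon}=|\kF_n(Q)|^{1-(2\sigma-1)^2+\epsilon}.
\]
Our second theorem retains nine tenths of this saving for all $n'\le n+2$. This includes the case $n'=n$, which is central to the applications in \cite{HT}.

\begin{theorem}\label{thm:main2}
Let $n\ge2$, $n'\le n+2$, and $\pi'\in\kF_{n'}$. If $Q,T\ge1$, $\epsilon>0$, and $\frac12\le\sigma\le1$, then
\[
\sum_{\pi\in\kF_n(Q)}N_{\pi\times\pi'}(\sigma,T)\ll_{F,n,\pi',\epsilon}Q_T^{\,n+1-\max\{2\sigma-1,\ \frac9{10}(n+1)(2\sigma-1)^2\}+\epsilon}.
\]
\end{theorem}

For fixed $F$ and $n\ge2$, Theorem \ref{thm:main} implies \eqref{eqn:HT} for every $\mathcal S$, with the factor $|\mathcal S|^4$ deleted. For $\mathcal S=\kF_n(Q)$ and all $n$ and $n'$, its exponent of $Q$ is strictly smaller than that of \eqref{eqn:PT} at every $\sigma<1$ in the range \eqref{eqn:PTrange}. We have concentrated on the $Q$-aspect. The bound \eqref{eqn:PT} is uniform in $F$, and it can be the stronger one if $\mathcal S$ is sparse or if $T$ or $C(\pi')$ is large.

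The main new tool is a large sieve inequality for $\kF_n(Q)$ (Theorem \ref{thm:sieve}). For sums of length $N$, its constant is essentially
\begin{equation}\label{eqn:Delta}
\Delta(N)=Q^{n+1}\max_{0\le j\le n}\Big(\frac{N}{Q^{j+1}}\Big)^{j/n},
\end{equation}
where $j$ runs over integers. This equals $Q^{n+1}$ for $N\le Q^2$ and $N$ for $N\ge Q^{2n}$, whereas the corresponding constant in \cite{PT} is $N+Q^{2n+1}$. The sieves of \cite{DK,TZ,HT,PT} estimate the correlation of each pair of representations separately. We instead write the whole dual form as a single Rankin--Selberg period. The problem then becomes one of counting rational points in a box whose shape is constrained by cuspidality. Geometric arguments and periods were used earlier by Venkatesh \cite{Venkatesh} for large sieve inequalities of a single level, and by Blomer \cite{Blomer} and Jana \cite{Jana} for second moments.

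We do not reach the density hypothesis, which would replace $4\sigma(1-\sigma)$ by $2(1-\sigma)$. The natural route towards it is a large sieve inequality with constant $N+Q^{n+1}$. Proposition \ref{prop:lower} shows that this strengthening of Theorem \ref{thm:sieve} is false for $F=\Q$ and every $n\ge2$.

\section{Applications}

From now on, implied constants may depend on $F$, $n$, $n'$, and auxiliary parameters such as $\epsilon$, $\delta$, and $A$. Constants implied in exponents, as in $Q^{O(\delta)}$, do not depend on these auxiliary parameters. We may always assume that $Q$ is large.

\subsection{Zero-free rectangles}

Taking $\sigma=\frac12+\eta$ and $T=Q^{\eta/(2n^2d)}$ in Theorem \ref{thm:main2} gives the following result.

\begin{corollary}
Let $n\ge2$, $n'\le n+2$, $\pi'\in\kF_{n'}$, and $0<\eta\le\frac12$. Apart from $O_{\pi',\eta}(Q^{-\eta}|\kF_n(Q)|)$ choices of $\pi\in\kF_n(Q)$, the function $L(s,\pi\times\pi')$ has no zero with $\re(s)\ge\frac12+\eta$ and $|\im(s)|\le Q^{\eta/(2n^2d)}$.
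\end{corollary}

\subsection{Central values}

The mean value estimate behind Theorem \ref{thm:main2} also yields the Lindel\"of hypothesis on average.

\begin{theorem}\label{thm:moment}
If $n\ge2$, $n'\le n+2$, $\pi'\in\kF_{n'}$, and $\epsilon>0$, then
\[
\sum_{\pi\in\kF_n(Q)}|L(\tfrac12,\pi\times\pi')|^2\ll_{\pi',\epsilon}Q^{n+1+\epsilon}.
\]
\end{theorem}

For trivial $\pi'$, the bound in \cite{PT} is larger by a factor of $Q^{1/4-1/(8n+4)}$. Bounds of Lindel\"of strength were obtained by Jana \cite{Jana} for $n'=n$ in level one, and by Jana and Nunes \cite{JanaNunes} for $n'=n-1$ in conductor-aspect families.

\subsection*{Overview of the paper}
Section \ref{sec:L} collects the facts about $L$-functions that we need. Section \ref{sec:vectors} constructs test vectors and expresses our sums as periods. The large sieve is proved in Section \ref{sec:sieve}, Theorem \ref{thm:moment} in Section \ref{sec:moment}, and Theorems \ref{thm:main} and \ref{thm:main2} in Section \ref{sec:zeros}. Section \ref{sec:lower} gives a lower bound for the large sieve constant.

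\section{Properties of \texorpdfstring{$L$}{L}-functions}\label{sec:L}

For the standard facts quoted here, see \cite[Section 3]{HT}.

\subsection{Standard $L$-functions}

Let $\cO$ be the ring of integers of $F$ and $D_F$ the absolute discriminant. For $v\mid\infty$, let $d(v)=[F_v:\R]$ and let $|\cdot|_v$ be the ordinary absolute value. Put $\kA_n=\{\pi\otimes|\det|^{it}\colon\pi\in\kF_n,\ t\in\R\}$. A finite set $\cA\subseteq\kA_n$ is \emph{separated} if, for each $\pi\in\kF_n$, the numbers $t$ with $\pi\otimes|\det|^{it}\in\cA$ are at least $1$ apart.

Each $\pi\in\kA_n$ has a conductor $\kq_\pi$, Satake parameters $\alpha_{j,\pi}(\kp)$, and Langlands parameters $\mu_{j,\pi}(v)$, where $1\le j\le n$. We have $|\alpha_{j,\pi}(\kp)|\le\N\kp^{1/2-1/(n^2+1)}$, and at least one $\alpha_{j,\pi}(\kp)$ vanishes if $\kp\mid\kq_\pi$. The analytic conductor
\[
C(\pi)=D_F^n\N\kq_\pi\prod_{v\mid\infty}\prod_{j=1}^n(3+|\mu_{j,\pi}(v)|^{d(v)})
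\]
satisfies $C(\pi\otimes|\det|^{it})\ll C(\pi)(1+|t|)^{nd}$.

Let $\bn=(\nu_\kp)_\kp$ denote a sequence of partitions, almost all empty. With $s_\nu$ the Schur polynomial, put
\[
\kn(\bn)=\prod_\kp\kp^{|\nu_\kp|},\qquad \N\bn=\N\kn(\bn),\qquad s_{\bn}(\pi)=\prod_\kp s_{\nu_\kp}(\alpha_{1,\pi}(\kp),\dots,\alpha_{n,\pi}(\kp)).
\]
Let $\ell(\bn)$ be the largest number of parts of any $\nu_\kp$. Then $s_{\bn}(\pi)=0$ if $\ell(\bn)>n$. Also, $s_{\bn}(\tilde\pi)=\overline{s_{\bn}(\pi)}$.

\subsection{Rankin--Selberg $L$-functions}

Let $\pi\in\kA_n$ and $\pi'\in\kA_{n'}$. The function $L(s,\pi\times\pi')$ is entire unless $\pi=\tilde\pi'\otimes|\det|^{it}$ for some $t$, in which case its only pole is a simple one at $1-it$. Its Satake parameters at $\kp$ have modulus at most $\N\kp$, and its Langlands parameters have real part greater than $-1$. We work with the modified Euler product
\[
L^\flat(s,\pi\times\pi')=\prod_\kp\prod_{j,j'}\big(1-\alpha_{j,\pi}(\kp)\alpha_{j',\pi'}(\kp)\N\kp^{-s}\big)^{-1}.
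\]
As in \cite{HT}, the two Cauchy identities give the Dirichlet coefficients of $L^\flat$ and $1/L^\flat$:
\begin{equation}\label{eqn:Cauchy}
\lambda^\flat_{\pi\times\pi'}(\kn)=\sum_{\kn(\bn)=\kn}s_{\bn}(\pi)s_{\bn}(\pi'),\qquad
\mu^\flat_{\pi\times\pi'}(\kn)=\pm\sum_{\kn(\bn)=\kn}s_{\bn}(\pi)s_{\bn^*}(\pi').
\end{equation}
Here $\bn^*$ consists of the dual partitions, and the sign depends only on $\kn$. Both coefficients are $O(\N\kn)$.

\begin{lemma}\label{lem:flat}
We have $L^\flat(s,\pi\times\pi')=E(s)L(s,\pi\times\pi')$, where $E(s)=\prod_{(\kp,\gamma)}(1-\gamma\N\kp^{-s})$ is a finite product. Each $\kp$ divides $\gcd(\kq_\pi,\kq_{\pi'})$ and occurs at most $nn'$ times, and $|\gamma|\le\N\kp$. If $q_E=\prod_{(\kp,\gamma)}\N\kp$, then the analytic conductor of $L(s,\pi\times\pi')$ satisfies
\[
q_E^2\,C(\pi\times\pi')\ll C(\pi)^{n'}C(\pi')^n.
\]
\end{lemma}

\begin{proof}
Let $\rho$ and $\rho'$ be the Weil--Deligne representations attached to $\pi_\kp$ and $\pi'_\kp$ by the local Langlands correspondence. Write $\rho_0$ for the inertial invariants in the kernel of the monodromy. The local $L$-factor is determined by the action of Frobenius on this space. The inclusion $\rho_0\otimes\rho_0'\subseteq(\rho\otimes\rho')_0$ gives the factorization.

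Let $e$ be the codimension of this inclusion, $r=\dim\rho_0$, and $r'=\dim\rho_0'$. We claim that $e\le(n-r)(n'-r')$. Both sides are additive in $\rho$ and in $\rho'$, so we may suppose that both are indecomposable. If inertia acts trivially on both, then $r=r'=1$ and $e=\min\{n,n'\}-1$. If it acts trivially on exactly one, then $e=0$. Otherwise $r=r'=0$. The claim holds in each case.

The conductor exponent is $a(\rho)=n-r+\mathrm{Sw}(\rho)$. The break decomposition gives $\mathrm{Sw}(\rho\otimes\rho')\le n'\mathrm{Sw}(\rho)+n\mathrm{Sw}(\rho')$. Hence
\[
n'a(\rho)+na(\rho')-a(\rho\otimes\rho')\ge(n-r)(n'-r')+e\ge2e.
\]
We conclude by using the archimedean bound $C(\pi_v\times\pi_v')\ll C(\pi_v)^{n'}C(\pi_v')^n$ of Brumley \cite[Appendix]{Humphries}.
\end{proof}

In particular, every zero of $L$ is a zero of $L^\flat$. By Li \cite[Theorem 2]{Li}, both $L(1+\epsilon,\pi\times\tilde\pi)$ and $\mathrm{Res}_{s=1}L(s,\pi\times\tilde\pi)$ are $O(C(\pi)^\epsilon)$. Lemma \ref{lem:flat} therefore gives
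\begin{equation}\label{eqn:Li}
\sum_{\N\bn\le x}\frac{|s_{\bn}(\pi)|^2}{\N\bn}\le x^\epsilon L^\flat(1+\epsilon,\pi\times\tilde\pi)\ll(xC(\pi))^{2\epsilon}\qquad(x\ge1).
\end{equation}

\subsection{An approximate functional equation}

Let $\delta>0$ be small. Fix a function $V\colon(0,\infty)\to[0,1]$ with bounded support that equals $1$ near $0$. Given $Q$ and $\pi'$, put
\begin{equation}\label{eqn:params}
\begin{gathered}
Z=QC(\pi'),\qquad \cL=(\log Z)^2,\qquad H=Z^\delta(Q^{n'}C(\pi')^n)^{1/2},\\
A_\pi(s)=\sum_\kn\frac{\lambda^\flat_{\pi\times\pi'}(\kn)}{\N\kn^s}V\Big(\frac{\N\kn}H\Big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:AFE}
Suppose that $\pi\in\kA_n$, $C(\pi)\le Q$, and $L(s,\pi\times\pi')$ has no pole with $|\im(s)|\le2\cL$. If $|t|\le\cL$, then
\[
L^\flat(\tfrac12+\delta+it,\pi\times\pi')\ll1+Z^{O(\delta)}\int_{-2\cL}^{2\cL}|A_\pi(\tfrac12+2\delta+iy)|\,dy.
\]
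\end{lemma}

\begin{proof}
We omit $\pi\times\pi'$ from the notation. The functional equation reads $L^\flat(s)=\Xi(s)\overline{L^\flat(1-\bar s)}$, where
\[
\Xi(s)=W\,(D_F^{nn'}\N\kq_{\pi\times\pi'})^{\frac12-s}\prod_{(v,\mu)}\frac{\Gamma_v(1-s+\bar\mu)}{\Gamma_v(s+\mu)}\prod_{(\kp,\gamma)}\frac{1-\gamma\N\kp^{-s}}{1-\bar\gamma\N\kp^{s-1}}.
\]
Here $|W|=1$, $\Gamma_v$ is $\Gamma_\R$ or $\Gamma_{\mathbb C}$, and $\mu$ runs over the Langlands parameters at $v$. Put $s_0=\frac12+\delta+it$ and
\[
G(s)=e^{(s-s_0)^2}C(\pi\times\pi')^{\frac{s-s_0}2}\prod_{\re(\mu)\le-\frac12}\frac{1-s+\bar\mu}{1-s_0+\bar\mu}\prod_{|\gamma|\ge\N\kp^{1/2}}\frac{1-\bar\gamma\N\kp^{s-1}}{1-\bar\gamma\N\kp^{s_0-1}}.
\]
Then $G$ is entire, $G(s_0)=1$, and $G\Xi$ is holomorphic for $\re(s)<\frac12$. The denominators in the two products defining $G$ have modulus $\ge\delta$ and $\gg|\gamma|\N\kp^{-1/2}$, respectively.

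Let $\frac12+2\delta\le x\le A$. Each pair $(\kp,\gamma)$ contributes $O(\N\kp^{x-1/2})$ to $G(x+iy)$ and to $(G\Xi)(1-x+iy)$. Stirling's formula and Lemma \ref{lem:flat} show that both quantities are
\begin{equation}\label{eqn:Gbound}
\ll Z^\delta\big(q_EC(\pi\times\pi')^{\frac12}\big)^{x-\frac12}e^{-(y-t)^2/2}\ll Z^\delta(HZ^{-\delta})^{x-\frac12}e^{-(y-t)^2/2}.
\end{equation}
By Cauchy's formula,
\[
2\pi iL^\flat(s_0)=\int_{(\frac12+2\delta)}L^\flat(s)\frac{G(s)\,ds}{s-s_0}-\int_{(\frac12-2\delta)}\overline{L^\flat(1-\bar s)}\,\frac{G(s)\Xi(s)\,ds}{s-s_0}.
\]
Write $L^\flat=A_\pi+(L^\flat-A_\pi)$ in both integrals. The terms with $A_\pi$ are acceptable by \eqref{eqn:Gbound}. In the other two terms, move the contours to $\re(s)=A$ and $\re(s)=1-A$. A pole of $L^\flat$ contributes $O(Z^{O(1)}e^{-\cL^2/2})$. Since $(L^\flat-A_\pi)(A+iy)\ll H^{3-A}$, the shifted integrals are $O(1)$ when $A$ is large.
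\end{proof}

\section{Test vectors and periods}\label{sec:vectors}

Write $G_n=\GL_n$. Let $P_n$ be the stabilizer of the row vector $e_n=(0,\dots,0,1)$, let $U_n$ be the upper unitriangular subgroup, and let $\delta_{B_n}$ be the modular character of the Borel subgroup. Put $K_n=G_n(\hO)$ and $K_1(\kq)=\{k\in K_n\colon e_nk\equiv e_n\bmod\kq\}$.

Let $\psi=\psi_\infty\psi_f$ be the standard character of $F\backslash\A$, and set $\psi(u)=\psi(\sum_iu_{i,i+1})$ for $u\in U_n(\A)$. Choose a finite id\`ele $\partial$ generating the inverse different, and put $t_n=\mathrm{diag}(\partial^{n-1},\dots,\partial,1)$. For $\bn\in\bigoplus_\kp\mathbb Z^n$, let $\varpi^{\bn}\in G_n(\A_f)$ be the diagonal matrix with entries $\varpi_\kp^{\nu_{\kp,i}}$ at $\kp$, where $\varpi_\kp$ is a uniformizer. We set $s_{\bn}=0$ unless every $\nu_\kp$ is a partition.

\subsection{Test vectors}

Let $X=(X_v)_{v\mid\infty}$ with each $X_v\ge1$, and put $|X|=\prod_vX_v^{d(v)}$. An \emph{$X$-derivative} is a composition of right derivatives by matrices in the Lie algebras $\mathfrak{gl}_n(F_v)$ whose entries have size at most $1$, and at most $1/X_v$ in the last row. Implied constants may depend on the order of the derivative.

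Let $B^-$ be the lower triangular subgroup of $P_n(F_\infty)$. Fix a nonnegative factorizable $w_0\in C_c^\infty(B^-)$ with $w_0(1)=1$. Define $W_0$ on $P_n(F_\infty)$ by $W_0(ub)=\psi(u)w_0(b)$ on the open set $U_n(F_\infty)B^-$, and by zero elsewhere.

\begin{lemma}\label{lem:vector}
Let $\pi\in\kA_n$, and suppose that $X_v\ge\prod_j(1+|\mu_{j,\pi}(v)|)$ for all $v\mid\infty$. There is a smooth $K_1(\kq_\pi)$-invariant cusp form $\phi_\pi\in\pi$ with the following properties.
\begin{enumerate}
\item For every $X$-derivative $\cD$, the Petersson norm of $\cD\phi_\pi$ is $O(C(\pi)^\epsilon)$.
\item Suppose that $\nu_{\kp,n}\ge0$ for all $\kp$, with equality when $\kp\mid\kq_\pi$. If $p\in P_n(F_\infty)$, then the Whittaker function of $\phi_\pi$ takes the value $W_0(p)\delta_{B_n}(\varpi^{\bn})^{1/2}s_{\bn}(\pi)$ at $pt_n\varpi^{\bn}$.
\end{enumerate}
\end{lemma}

At real places, these are the analytic newvectors of Jana and Nelson \cite{JN}. We also need complex places and derivatives of every order, so we give an algebraic proof. For related uses of the center of the enveloping algebra, see \cite{Kostant,Jacquet,Nelson}.

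\begin{proof}
At the finite places we take the newvectors of \cite{JPSS1}, normalized to equal $1$ at $t_n$. Their values on the torus are the Schur polynomials in (2), by Shintani's formula and its extension to ramified representations by Matringe and Miyauchi \cite{Matringe,Miyauchi}. At $v\mid\infty$, the restrictions to $P_n(F_v)$ of the smooth Whittaker functions of $\pi_v$ include every smooth $\psi$-equivariant function of compact support modulo $U_n(F_v)$ \cite{Jacquet,Kemarsky}. We choose archimedean Whittaker functions whose product restricts to $W_0$. This gives (2).

Let $S$ consist of the archimedean places and the primes dividing $D_F\kq_\pi$. Consider a factorizable $\phi\in\pi$ whose local Whittaker functions $W_v$ are spherical with $W_v(1)=1$ outside $S$. The Rankin--Selberg method \cite[Section 4]{JS} gives
\[
\|\phi\|^2=e^{O(|S|)}\mathop{\mathrm{Res}}_{s=1}L^S(s,\pi\times\tilde\pi)\prod_{v\in S}\int_{U_n(F_v)\backslash P_n(F_v)}|W_v|^2.
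\]
For the newvector at $\kp$, the local integral is $\ll\prod_{i,j}(1-\alpha_{i,\pi}(\kp)\overline{\alpha_{j,\pi}(\kp)}\N\kp^{-1})^{-1}\ll1$. In view of Li's bound, (1) follows from the next claim. \emph{An $X$-derivative acts on restrictions of Whittaker functions to $P_n(F_v)$ as a differential operator whose coefficients are locally bounded, uniformly in $\pi$.}

The complexification of $\mathfrak{gl}_n(F_v)$ is one copy of $\mathfrak{gl}_n(\mathbb C)$ or the sum of two. We work in one copy, with standard basis $E_{ij}$. Let $\mathcal U$ be the algebra generated by the $E_{ij}$ with $i<n$, which are the directions tangent to $P_n$. The functional $\Lambda(W)=W(1)$ satisfies $\Lambda E_{i,i+1}=c\Lambda$ for a constant $c\ne0$, and $\Lambda E_{ij}=0$ for $j>i+1$.

Consider the Capelli determinant
\[
\sum_{w\in S_n}\mathrm{sgn}(w)E'_{w(1)1}\cdots E'_{w(n)n}=\sum_{k=0}^n\mathcal C_kx^{n-k},\qquad E'_{ij}=E_{ij}+(x+\tfrac{n+1}2-i)\mathbf 1_{i=j}.
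\]
Each $\mathcal C_k$ is central. It acts on $\pi_v$ by the $k$-th elementary symmetric function $z_k$ of the infinitesimal character. By the archimedean Langlands classification, the coordinates of this character are $O(1+|\mu_{j,\pi}(v)|)$, $1\le j\le n$, in some order. Hence $z_k\ll X_v$.

Give $E_{ij}$ the degree $i-j+1$, so that commutators lower the degree by one. Then $\mathcal C_k$ has degree $k$, and its leading part is the sum of the principal $k\times k$ minors. Each of its monomials has at most one factor from the last row, and taking commutators preserves this property. Reorder each monomial so that the $E_{ij}$ with $i<j$ come first and the factor from the last row comes next. All remaining factors have positive degree. Applying $\Lambda$, we obtain
\[
z_k\Lambda=(-c)^{k-1}\Lambda E_{n,n-k+1}+\sum_{j>n-k+1}\Lambda E_{nj}u_{jk}+\Lambda u_k\qquad(1\le k\le n),
\]
where $u_{jk},u_k\in\mathcal U$ do not depend on $\pi$. By induction on $k$, it follows that $\Lambda E_{nj}=\sum_{k=0}^nz_k\Lambda u'_{jk}$, where the $u'_{jk}\in\mathcal U$ do not depend on $\pi$. It is essential that this expression is linear in the $z_k$.

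For $p\in P_n(F_v)$ we have $(E_{nj}W)(p)=\Lambda\big((\mathrm{Ad}(p)E_{nj})\pi_v(p)W\big)$, and $\mathrm{Ad}(p)$ preserves $\mathcal U$. Therefore $E_{nj}$ acts on restrictions to $P_n(F_v)$ as $\sum_kz_k\mathcal T_{jk}$, where the $\mathcal T_{jk}$ are differential operators with smooth coefficients independent of $\pi$. Since $z_k/X_v\ll1$, the claim follows by composition.
\end{proof}

\subsection{Periods}\label{subsec:periods}

Let $\cA\subseteq\kA_n$ be a separated set with conductors $C(\pi)\le Q$. We can divide it into $O((\log Q)^d)$ parts, on each of which $X_v/2<\prod_j(1+|\mu_{j,\pi}(v)|)\le X_v$ for a single $X$. In proving mean value estimates we may treat each part separately. We therefore assume that $\cA$ is one such part, so that
\begin{equation}\label{eqn:level}
\N\kq_\pi\ll Q/|X|\qquad(\pi\in\cA).
\end{equation}
Let $(c_\pi)_{\pi\in\cA}$ satisfy $\sum|c_\pi|^2=1$, and put
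\[
S(\bn)=\sum_{\pi\in\cA}c_\pi s_{\bn}(\pi),\qquad f_\kq=\sum_{\pi\in\cA,\ \kq_\pi=\kq}c_\pi\phi_\pi.
\]
Twists of distinct members of $\kF_n$ are orthogonal on $G_n(F)\backslash G_n(\A)^1$. For twists of the same member, we integrate over the central $\R_{>0}$ and use the mean value theorem for exponential sums with $1$-spaced frequencies. Lemma \ref{lem:vector} thus gives, for every $X$-derivative $\cD$ and every $N>0$,
\begin{equation}\label{eqn:norm}
\sum_\kq\int_{G_n(F)\backslash\{g\colon|\det g|\asymp1/N\}}|\cD f_\kq(g)|^2\,dg\ll Q^\epsilon.
\end{equation}

Let $x\in\A_f^n$ be a row vector. If there is $k\in K_n$ with $xk\in e_n+\kq\hO^n$, put $f_\kq(g;x)=f_\kq(gk)$. Otherwise put $f_\kq(g;x)=0$. This is well defined, and $f_\kq(gk;xk)=f_\kq(g;x)$ for all $k\in K_n$. Hence
\[
\Psi(g)=\sum_\kq f_\kq(g;e_ng_f)
\]
is a function on $P_n(F)\backslash G_n(\A)/K_n$. Its constant terms along the proper standard parabolic subgroups vanish. Its Whittaker function satisfies
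\begin{equation}\label{eqn:WPsi}
W_\Psi(pt_n\varpi^{\bn})=W_0(p)\delta_{B_n}(\varpi^{\bn})^{1/2}S(\bn)\qquad(p\in P_n(F_\infty))
\end{equation}
for all $\bn$. Indeed, if $\bn$ fails the hypothesis of Lemma \ref{lem:vector}(2) for some $\pi$, then that $\pi$ contributes zero to both sides.

We next use the partial Fourier coefficients of Rankin--Selberg theory. For $1\le m\le n$, embed $G_m$ in the upper left corner of $G_n$. Let $Y_m$ be the unipotent radical of the standard parabolic subgroup of type $(m,1,\dots,1)$. For a function $\varphi$ on $P_n(F)\backslash G_n(\A)$, put
\[
\varphi_m(g)=\int_{Y_m(F)\backslash Y_m(\A)}\varphi(yg)\overline{\psi(y)}\,dy.
\]
The nonconstant Fourier coefficients of $\varphi_m$ along the unipotent radical of $P_m$ are the functions $\varphi_{m-1}(\gamma g)$ with $\gamma\in P_{m-1}(F)\backslash G_{m-1}(F)$. Since $\varphi_n=\varphi$, repeated use of Bessel's inequality gives
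\begin{equation}\label{eqn:Bessel}
\int_{P_m(F)Y_m(\A)\backslash G_n(\A)}|\varphi_m|^2\le\int_{P_n(F)\backslash G_n(\A)}|\varphi|^2.
\end{equation}

Equip $\cH_m=P_m(F_\infty)\times G_m(\A_f)$ with a left Haar measure. For $h\in\cH_m$, put
\[
\iota(h)=\mathrm{diag}(\partial^{n-m}h,t_{n-m}),\qquad \Psi^{(m)}(h)=|\det h|^{-\frac{n-m}2}\Psi_m(\iota(h)).
\]
In particular, $\Psi^{(n)}=\Psi$. Let $\cH_m(N)=\{h\in\cH_m\colon1\le N|\det(t_m^{-1}h)|\le2\}$.

\begin{lemma}\label{lem:pairing}
Let $\Psi'$ and $S'$ be constructed in the same way on $G_{n'}$, and let $m\le\min\{n,n'\}$. There is a bounded function $w\ge0$, compactly supported in $(0,\infty)$ and $\gg1$ on $[\frac12,1]$, such that
\[
\int_{P_m(F)\backslash\cH_m(N)}\Psi^{(m)}\overline{\Psi'^{(m)}}=\sum_{\ell(\bn)\le m}S(\bn)\overline{S'(\bn)}\,w\Big(\frac{\N\bn}N\Big).
\]
The function $w$ depends only on $F$, $m$, $n$, and $n'$.
\end{lemma}

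\begin{proof}
Since the constant terms vanish, the Fourier expansions just described unfold the left side to the integral over $U_m(\A)\backslash\cH_m(N)$ of the product of the Whittaker functions. By \eqref{eqn:WPsi}, the Whittaker function of $\Psi^{(m)}$ at $pt_m\varpi^{\bn}$ equals
\[
|\det pt_m|^{-\frac{n-m}2}W_0(p)\delta_{B_m}(\varpi^{\bn})^{1/2}S(\bn).
\]
The Iwasawa decomposition of $G_m(\A_f)$ now gives the identity. Here $w(x)$ is a positive constant times the integral of $W_0(p)\overline{W_0'(p)}|\det p|^{m-(n+n')/2}$ over those $p\in U_m(F_\infty)\backslash P_m(F_\infty)$ with $x\le|\det p|\le2x$. The integrand is continuous, nonnegative, compactly supported, and positive at the identity.
\end{proof}

\section{A large sieve inequality for the universal family}\label{sec:sieve}

Recall the definition \eqref{eqn:Delta} of $\Delta(N)$.

\begin{theorem}\label{thm:sieve}
Let $Q,N\ge1$, and let $\cA\subseteq\kA_n$ be a separated set with $C(\pi)\le Q$ for all $\pi\in\cA$. For all complex numbers $a(\bn)$,
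\[
\sum_{\pi\in\cA}\Big|\sum_{\N\bn\le N}a(\bn)s_{\bn}(\pi)\Big|^2\ll(NQ)^\epsilon\Delta(N)\sum_{\N\bn\le N}|a(\bn)|^2.
\]
In particular, $|\cA|\ll Q^{n+1+\epsilon}$.
\end{theorem}

The terms with $\ell(\bn)\le1$ are the Dirichlet coefficients of $L(s,\pi)$, and no coprimality condition is imposed. We will deduce the theorem from the more flexible Proposition \ref{prop:key}. We keep the notation of Section \ref{subsec:periods} and assume that $N\gg1$.

\subsection{Preliminaries}

By reduction theory, there is a compact set $\Omega\subseteq G_n(\A)$ such that each coset $G_n(F)g$ contains a point $a\omega$ with $\omega\in\Omega$ and $a=\mathrm{diag}(a_1,\dots,a_n)$. Here $a_1\ge\dots\ge a_n>0$ are real numbers embedded diagonally in $F_\infty$. Fix such a point in each coset, and put $b_i=b_i(g)=a_i^{-d}$. If $|\det g|\asymp1/N$, then
\[
b_1\le\dots\le b_n,\qquad b_1\cdots b_n\asymp N.
\]
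Let $\mathrm{ht}$ be the ad\`elic height of a vector, that is, the product of its normalized local maximum norms. Then
\begin{equation}\label{eqn:minima}
b_1(g)\asymp b_{\min}(g)\coloneqq\min_{\xi\in F^n-\{0\}}\mathrm{ht}(g^{-1}\xi),\qquad b_n(g)^{-1}\asymp\min_{\bv\in F^n-\{0\}}\mathrm{ht}(\bv g).
\end{equation}
Throughout, $\bv$ is a row vector and $\xi$ is a column vector.

Fix an $X$-derivative $\cD$, and put $f(g;x)=\sum_\kq(\cD f_\kq)(g;x)$. For $x\in\hO^n$, expand
\[
f(g;x)=\sum_{y\in(\A_f/\partial\hO)^n}\hat f(g;y)\psi_f(xy).
\]
Let $\kq'$ be a proper divisor of $\kq$. The sum of $f_\kq(g;x)$ over the $x\bmod\kq$ in a fixed class modulo $\kq'$ is either identically zero or a translate of the trace of $f_\kq$ to $K_1(\kq')$. This trace vanishes because the conductor is exactly $\kq$. So $f_\kq$ contributes only to those $y$ whose annihilator equals $\kq$, and distinct $\kq$ are orthogonal in the variable $x$. By Parseval's identity and \eqref{eqn:norm}, the function $\mathcal M(g)=\sum_y|\hat f(g;y)|^2$ satisfies
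\begin{equation}\label{eqn:M}
\int_{G_n(F)\backslash\{g\colon|\det g|\asymp1/N\}}\mathcal M(g)\,dg\ll Q^\epsilon.
\end{equation}

Now fix $g=a\omega$ with $|\det g|\asymp1/N$. For $\xi\in F^n$ and $0\le j\le n$, put
\[
B(\xi)=\hat f(g;\omega_f^{-1}\xi),\qquad \kd_j(\xi)=\{z\in\cO\colon z\xi_k\in\cO\text{ for all }k>j\}.
\]
Thus $\kd_0\subseteq\dots\subseteq\kd_n=\cO$. By \eqref{eqn:level} and the compactness of $\Omega$, we have $B(\xi)=0$ unless
\begin{equation}\label{eqn:denominator}
\N\kd_0(\xi)\ll Q/|X|.
\end{equation}

\subsection{Decay in the cusp}

The next lemma says that the denominators of $\xi$ limit how far the corresponding Fourier coefficient extends into the cusp.

\begin{lemma}\label{lem:decay}
Let $1\le j<n$, and suppose that $b_n/b_j=\varrho\,|X|\,\N\kd_j(\xi)$ with $\varrho\ge1$. Then $B(\xi)\ll_A(Qb_n/b_1)^{O(1)}\varrho^{-A}$ for every $A>0$.
\end{lemma}

\begin{proof}
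We may assume \eqref{eqn:denominator}. The function $\varphi(h)=\hat f(h;\omega_f^{-1}\xi)$ is a linear combination of $K_n$-translates of one $\cD f_\kq$, with coefficients of total modulus at most $1$. In particular, it is cuspidal.

The set $U_n(\A)g$ lies in $G_n(F)a\Omega'$ for a fixed compact set $\Omega'$. For any fixed compact $\Omega''$, the projection of $a\Omega''$ to $G_n(F)\backslash G_n(\A)$ has fibers of size $\ll(b_n/b_1)^{O(1)}$. The Sobolev inequality and \eqref{eqn:norm} therefore show that
\begin{equation}\label{eqn:sup}
\cD'\varphi\ll(Qb_n/b_1)^{O(1)}\quad\text{on }U_n(\A)g
\end{equation}
for every $X$-derivative $\cD'$. The exponent does not depend on the order of $\cD'$.

For $v\mid\infty$, let $(w_{1,v},\dots,w_{n,v})$ be the vector $e_n\omega_v^{-1}$, rescaled to have maximum norm $1$. Put
\[
\tau_{i,v}=\max\{1,X_v|w_{1,v}|_v,\dots,X_v|w_{i,v}|_v\},\qquad |\tau_i|=\prod_{v\mid\infty}\tau_{i,v}^{d(v)}.
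\]
Then $1=|\tau_0|\le\dots\le|\tau_n|=|X|$. Call an interval $[i,k)$ with $1\le i<k\le n$ \emph{short} if
\[
\frac{b_k}{b_i}<\varrho^{1/n}\frac{|\tau_i|}{|\tau_{i-1}|}\cdot\frac{\N\kd_{k-1}}{\N\kd_k}.
\]
Suppose that short intervals cover $\{j,\dots,n-1\}$. In a minimal cover, the left endpoints are distinct, and the right endpoints are distinct and exceed $j$. Multiplying the inequalities gives $b_n/b_j<\varrho|X|\N\kd_j$, a contradiction. So there is an $l\in\{j,\dots,n-1\}$ that lies in no short interval.

Let $z=(z_{ik})$ run over the matrices supported on $i\le l<k$. By cuspidality,
\[
B(\xi)=\varphi(g)=\sum_{\eta\ne0}\varphi_\eta,\qquad \varphi_\eta=\int_{(F\backslash\A)^{l(n-l)}}\varphi((1+z)g)\,\overline{\psi\Big(\sum\eta_{ik}z_{ik}\Big)}\,dz,
\]
where $\eta$ runs over such matrices with entries in $F$. Suppose that $\varphi_\eta\ne0$. Let $i$ index the first nonzero row of $\eta$, and let $\eta_{ik}$ be the last nonzero entry in that row.

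First consider the finite places. The function $\varphi$ is right invariant under the stabilizer in $K_n$ of $\omega_f^{-1}\xi\bmod\partial\hO^n$. Hence there is a fixed integer $M_0\ge1$ such that $\varphi((1+z)g)$ is invariant under $z\mapsto z+M_0z'$ whenever $z'$ and $z'\xi$ have entries in $\hO$. Put $M_1=M_0D_F$. By duality, each row of $M_1\eta$ lies in $\cO^{n-l}+\cO(\xi_{l+1},\dots,\xi_n)$. In row $i$, the multiplier of $(\xi_{l+1},\dots,\xi_n)$ must lie in $\kd_k$, because the entries beyond $k$ vanish. Thus $M_1\eta_{ik}\in\kd_k\kd_{k-1}^{-1}$, and so $|\N\eta_{ik}|\gg\N\kd_k/\N\kd_{k-1}$. Since $[i,k)$ is not short, there is a place $v\mid\infty$ with
\begin{equation}\label{eqn:frequency}
|\eta_{ik}|_v\frac{a_i}{a_k}\cdot\frac{\tau_{i-1,v}}{\tau_{i,v}}\gg\varrho^{1/(nd)}.
\end{equation}

Define $z^*\in\mathfrak{gl}_n(F_v)$ as follows. Put $z^*_{ik}=\tau_{i-1,v}/\tau_{i,v}$. If $\tau_{i-1,v}>1$, choose $i'<i$ with $X_v|w_{i',v}|_v=\tau_{i-1,v}$ and put $z^*_{i'k}=-z^*_{ik}w_{i,v}/w_{i',v}$. All other entries are zero. The entries of $z^*$ have size at most $1$, and $e_n\omega_v^{-1}z^*\ll1/X_v$. So $\omega_v^{-1}z^*\omega_v$ is a bounded multiple of an $X$-derivative.

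Differentiating $\varphi((1+z)g)$ with respect to $z$ in the direction $az^*a^{-1}$ applies this derivative to $\varphi$. The rows of $\eta$ above row $i$ vanish, so the frequency of the character along $F_v\cdot az^*a^{-1}$ is the left side of \eqref{eqn:frequency}. Each integration by parts therefore saves $\varrho^{1/(nd)}$.

Let $\|\eta\|$ be the largest archimedean absolute value of an entry of $\eta$. Integration by parts in the corresponding coordinate likewise saves $\gg\|\eta\|/|X|$. By \eqref{eqn:sup},
\[
\varphi_\eta\ll_A(Qb_n/b_1)^{O(1)}\varrho^{-A}(1+\|\eta\|/Q)^{-A}.
\]
The entries of $\eta$ lie in $(M_1\kd_0)^{-1}$, so summing over $\eta$ costs a factor of $Q^{O(1)}$.
\end{proof}

\subsection{Counting rational points}

Call $\xi\in F^n$ \emph{good} if
\[
b_n\le Q^\epsilon|X|\,\N\kd_j(\xi)\,b_j\qquad\text{for all }1\le j\le n.
\]

\begin{lemma}\label{lem:count}
Let $x\in F_\infty^n$. The number of good $\xi$ that satisfy \eqref{eqn:denominator} and $|\xi_i-x_i|_v\le X_va_i$ for all $i$ and all $v\mid\infty$ is
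\[
\ll1+\frac{Q^{2+\epsilon}}{b_n}\prod_{i<n}\Big(1+\frac Q{b_i}\Big).
\]
\end{lemma}

\begin{proof}
We may suppose that there are at least two such points. Let $k$ be the last coordinate in which they do not all agree. Then $\kd=\kd_k(\xi)$ is the same for all of them. Put $Q_0=Q/|X|$. For each $\xi$, Minkowski's theorem provides a nonzero $q\in\kd_0(\xi)\subseteq\kd$ with $|q|_v\ll Q_0^{1/d}$ for all $v\mid\infty$. It suffices to count the pairs $(q,q\xi)$.

The point $(q,q\xi_k)$ lies in the lattice $\kd\times\cO\subseteq F_\infty^2$. It also lies in the symmetric convex body
\[
|z_1|_v\ll Q_0^{1/d},\qquad |z_2-x_kz_1|_v\ll Q_0^{1/d}X_va_k\qquad(v\mid\infty),
\]
which has volume $\asymp Q_0^2|X|/b_k$. By the choice of $k$, two of these points are linearly independent over $F$. Multiplying them by an integral basis of $\cO$, we see that a bounded dilate of the body contains $2d$ lattice points that are independent over $\R$. The number of lattice points in such a body is $\ll$ its volume divided by the covolume of the lattice. Since $\xi$ is good, there are
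\[
\ll\frac{Q^2}{|X|\,\N\kd\,b_k}\le\frac{Q^{2+\epsilon}}{b_n}
\]
possibilities for $(q,q\xi_k)$.

Given $q$, each $q\xi_i\in\cO$ with $i<k$ lies in a product of intervals and discs of total volume $\ll Q/b_i$. By the product formula, this leaves $O(1+Q/b_i)$ possibilities. The coordinates beyond $k$ are fixed.
\end{proof}

\subsection{The main inequality}

For $|\det g|\asymp1/N$, define
\[
\kappa(g)=\begin{cases}N+Q^2\prod_{i<n}(Q+b_i(g))&\text{if }b_n(g)/b_1(g)\le Q^{1+2\epsilon},\\ N&\text{otherwise.}\end{cases}
\]
Given $m$, let $R$ be the set of lower triangular $r\in G_n(F_\infty)$ that agree with the identity in the first $m-1$ rows, and for which the entries of $r_v-1$ have size at most $\frac12$, and at most $1/(2X_v)$ in the last row.

\begin{proposition}\label{prop:key}
Let $1\le m\le n$. Let $\cE\subseteq\cH_m(N)$ be a closed set that is left $P_m(F)$-invariant and right $K_m$-invariant. Put $\cE^+=P_n(F)Y_m(\A)\iota(\cE)RK_n$. Then
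\[
\int_{P_m(F)\backslash\cE}|\Psi^{(m)}|^2\ll Q^{2\epsilon}\sup_{g\in\cE^+}\kappa(g).
\]
\end{proposition}

\begin{proof}
When the last row of $r-1$ is multiplied by $X$, the set $R$ becomes a fixed box. Derivatives in the rescaled coordinates are bounded combinations of $X$-derivatives, since $r^{-1}$ has last row $e_n+O(1/X_v)$. The Sobolev inequality therefore gives
\[
|\Psi_m(\iota(h))|^2\ll|X|^n\sum_{\cD}\int_R|(\cD\Psi)_m(\iota(h)r)|^2\,dr,
\]
where $\cD$ runs over $O(1)$ $X$-derivatives of bounded order. For $h\in\cE$, the right side is unchanged if $\cD\Psi$ is replaced by $\mathbf 1_{\cE^+}\cD\Psi$.

The product map $(Y_mP_m)(F_\infty)\times R\to G_n(F_\infty)$ is injective and a local diffeomorphism. Together with the Iwasawa decomposition at the finite places, this shows that $(h,r)\mapsto\iota(h)r$ induces an injection
\[
(P_m(F)\backslash\cH_m/K_m)\times R\longrightarrow P_m(F)Y_m(\A)\backslash G_n(\A)/K_n.
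\]
Under this map the invariant measure pulls back to a measure comparable to $|\det h|^{m-n}\,dh\,dr$. Applying \eqref{eqn:Bessel} to $\mathbf 1_{\cE^+}\cD\Psi$, we obtain
\[
\int_{P_m(F)\backslash\cE}|\Psi^{(m)}|^2\ll\sum_{\cD}|X|^n\int_{P_n(F)\backslash\cE^+}|\cD\Psi|^2.
\]

Let $\mathcal B$ be the set of $x\in F_\infty^n$ within $1/X_v$ of $e_n$ in the maximum norm at every $v\mid\infty$. On $\cE^+$ we have $|\det g|\asymp1/N$ and $e_ng_\infty\in\mathcal B$. The cosets in $P_n(F)\backslash G_n(F)$ correspond to the nonzero vectors $\bv=e_n\gamma$. So each term in the sum over $\cD$ is at most the integral over $G_n(F)\backslash G_n(F)\cE^+$ of
\[
\Sigma(g)=|X|^n\sum_{\bv\in F^n,\ \bv g_\infty\in\mathcal B}|f(g;\bv g_f)|^2.
\]
The domain of integration has bounded volume. By \eqref{eqn:M}, it remains to prove that
\begin{equation}\label{eqn:pointwise}
\Sigma(g)\ll N+Q^\epsilon\kappa(g)\mathcal M(g).
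\end{equation}

We may take $g=a\omega$. Let $\Gamma=\{\bv\in F^n\colon\bv\omega_f\in\hO^n\}$, which is one of finitely many lattices. Let $\Gamma^*$ be its dual with respect to $\psi_\infty$. Then $f(g;\bv g_f)=0$ for $\bv\notin\Gamma$, while
\[
f(g;\bv g_f)=\sum_{\xi\in F^n/\Gamma^*}B(\xi)\overline{\psi_\infty(\bv\xi)}\quad(\bv\in\Gamma),\qquad \sum_{\xi\in F^n/\Gamma^*}|B(\xi)|^2=\mathcal M(g).
\]

Suppose that $B(\xi)\ne0$ and $\xi$ is not good. Apply Lemma \ref{lem:decay} with the $j$ that maximizes $\varrho$. Then $\varrho>Q^\epsilon$, and $b_n/b_1\ll\varrho Q$ by \eqref{eqn:denominator}. Hence $B(\xi)\ll_A(Qb_n/b_1)^{-A}$ for all $A$. There are $O(Q^{n+1})$ classes with $B(\xi)\ne0$. The number of $\bv\in\Gamma$ with $\bv g_\infty\in\mathcal B$ is $\ll\prod_i(1+b_i)\ll N(b_n/b_1)^n$. So the classes that contain a point which is not good contribute $O(N)$ to $\Sigma(g)$. If $b_n/b_1>Q^{1+2\epsilon}$, no other class has $B(\xi)\neq0$, and \eqref{eqn:pointwise} follows.

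Otherwise, let $B^*$ be the restriction of $B$ to the classes consisting entirely of good points. Fix a nonnegative Schwartz function $\Phi$ on $F_\infty^n$ that is at least $1$ on the unit ball and whose Fourier transform has sufficiently small support. Majorize the condition $\bv g_\infty\in\mathcal B$ by $\Phi(X(\bv g_\infty-e_n))$, expand the square, and apply Poisson summation over $\Gamma$. The contribution of $B^*$ to $\Sigma(g)$ is then
\[
\ll N\sum_{\xi\in F^n/\Gamma^*}\ \sum_{\substack{\xi'\in F^n\\ |\xi_i'-\xi_i|_v\le X_va_i\text{ for all }i,v}}|B^*(\xi)B^*(\xi')|.
\]
We use $2|B^*(\xi)B^*(\xi')|\le|B^*(\xi)|^2+|B^*(\xi')|^2$, symmetry, and Lemma \ref{lem:count}. As $N\asymp b_1\cdots b_n$, the last display is $\ll Q^\epsilon\kappa(g)\mathcal M(g)$. This proves \eqref{eqn:pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Suppose that $b_n/b_1\le Q^{1+2\epsilon}$, and let $J\subseteq\{1,\dots,n-1\}$ have $j$ elements. Then
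\[
\Big(\prod_{i\in J}b_i\Big)^n\asymp N^j\prod_{i\in J}\prod_{k\notin J}\frac{b_i}{b_k}\le N^jQ^{(1+2\epsilon)j(n-j-1)},
\]
because the factors with $k=n$ are at most $1$. Expanding the product in the definition of $\kappa$ gives
\begin{equation}\label{eqn:kappa}
\kappa(g)\ll N+Q^{O(\epsilon)}\max_{0\le j<n}Q^{n+1-j}N^{\frac jn}Q^{\frac{j(n-j-1)}n}\ll Q^{O(\epsilon)}\Delta(N).
\end{equation}
Now apply Lemma \ref{lem:pairing} with $\Psi'=\Psi$ and $m=n$, and Proposition \ref{prop:key} with $\cE=\cH_n(N)$. We find that
\[
\sum_{N/2\le\N\bn\le N}|S(\bn)|^2\ll Q^{O(\epsilon)}\Delta(N).
\]
The theorem follows by dyadic summation and duality.
\end{proof}

\begin{corollary}\label{cor:MVT}
Let $\cA$ be as in Theorem \ref{thm:sieve}, let $\pi'\in\kF_{n'}$, and let $k\ge1$. For $1\le i\le k$, let $\theta^{(i)}$ denote one of $\lambda^\flat$ and $\mu^\flat$. If $|c(\kn_1,\dots,\kn_k)|\le1$, then
\[
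\sum_{\pi\in\cA}\Big|\sum_{\N(\kn_1\cdots\kn_k)\le N}c(\kn_1,\dots,\kn_k)\prod_{i=1}^k\frac{\theta^{(i)}_{\pi\times\pi'}(\kn_i)}{\sqrt{\N\kn_i}}\Big|^2\ll_k(NQC(\pi'))^\epsilon\Delta(N).
\]
\end{corollary}

\begin{proof}
The terms with $\kn_1\cdots\kn_k=\kn$ form a polynomial $p_\kn$ in the Satake parameters of $\pi$, whose coefficients do not depend on $\pi$. At each $\kp$, it is symmetric and homogeneous of degree $\mathrm{ord}_\kp\kn$. Thus $p_\kn=\sum a(\bn)s_{\bn}$, where $\kn(\bn)=\kn$ and $\ell(\bn)\le n$. By the orthogonality of the characters of the unitary group, $\sum|a(\bn)|^2$ is at most the maximum of $|p_\kn|^2$ over parameters of modulus $1$.

For such parameters, \eqref{eqn:Cauchy} and the Cauchy--Schwarz inequality give $|\theta^{(i)}(\kn)|^2\ll\N\kn^\epsilon r(\kn)$, where $r(\kn)=\sum_{\kn(\bn)=\kn}|s_{\bn}(\pi')|^2$. By the divisor bound,
\[
\sum_{\N\bn\le N}|a(\bn)|^2\ll N^{2\epsilon}\Big(\sum_{\N\kn\le N}\frac{r(\kn)}{\N\kn}\Big)^k.
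\]
Now use \eqref{eqn:Li} and Theorem \ref{thm:sieve}, and rescale $\epsilon$.
\end{proof}

\section{Second moments of Rankin--Selberg \texorpdfstring{$L$}{L}-functions}\label{sec:moment}

In this section, $n\ge2$, $n'\le n+2$, and implied constants may depend on $\pi'\in\kF_{n'}$. A fixed cusp form decays rapidly, and this confines our period to the region where $\kappa$ is smallest.

\begin{proposition}\label{prop:moment}
Let $\cA$ be as in Theorem \ref{thm:sieve}. The function $V$ in \eqref{eqn:params} can be chosen, independently of $\cA$ and $Q$, so that
\[
\sum_{\pi\in\cA}|A_\pi(\tfrac12+2\delta+iy)|^2\ll Q^{n+1+O(\delta)}\qquad(|y|\le2\cL).
\]
\end{proposition}

\begin{proof}
Put $m=\min\{n,n'\}$, and take $\epsilon=\delta$. Let $\Psi'$ be constructed from the single representation $\tilde\pi'$, and let $w$ be as in Lemma \ref{lem:pairing}. Put $I_\pi(N)=\sum_\kn\lambda^\flat_{\pi\times\pi'}(\kn)w(\N\kn/N)$, which vanishes unless $N\gg1$. We first show that
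\begin{equation}\label{eqn:I}
\sum_{\pi\in\cA}|I_\pi(N)|^2\ll NQ^{n+1+O(\delta)}\qquad(1\ll N\ll Q^{n'/2+\delta}).
\end{equation}
By duality, \eqref{eqn:Cauchy}, and Lemma \ref{lem:pairing}, we must estimate
\[
\sum_\pi c_\pi I_\pi(N)=\int_{P_m(F)\backslash\cH_m(N)}\Psi^{(m)}\overline{\Psi'^{(m)}}.
\]
Let $\cE=\{h\in\cH_m(N)\colon b_{\min}(h)\ge N^{1/n'}Q^{-\delta}\}$.

Suppose that $h\notin\cE$. The value $\Psi'^{(m)}(h)$ involves only the values of $\phi_{\tilde\pi'}$ at points $g'=y\iota(h)k$ of $G_{n'}(\A)$. Taking $\xi$ supported on the first $m$ coordinates in \eqref{eqn:minima}, we see that $b_1(g')\ll b_{\min}(h)$. Hence $b_{n'}(g')/b_1(g')\gg Q^\delta$, and the rapid decay of $\phi_{\tilde\pi'}$ gives $\Psi'^{(m)}(h)\ll_AQ^{-A}$. Since $m\in\{n,n'\}$, the integrand vanishes unless $e_mh_f\in\hO^m$. By Siegel's mean value formula, this condition defines a subset of $P_m(F)\backslash\cH_m(N)$ of measure $O(N)$. The Cauchy--Schwarz inequality, Proposition \ref{prop:key}, and \eqref{eqn:kappa} now show that the complement of $\cE$ contributes $O(1)$.

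We claim that $b_{n-1}(g)\ll Q^{1+O(\delta)}$ for $g\in\cE^+$. Suppose first that $n'\le n$. For $h\in\cE$ we have $b_m(h)\ll N/b_1(h)^{m-1}\ll N^{1/n'}Q^{O(\delta)}\ll Q$. Let $y\in Y_m(\A)$, let $\bv\in F^n$ be nonzero, and let $\bv'$ consist of its first $m$ coordinates. If $\bv'\ne0$, then $\mathrm{ht}(\bv y\iota(h))\gg\mathrm{ht}(\bv'h)\gg1/Q$. If $\bv'=0$, the first nonzero coordinate shows that $\mathrm{ht}(\bv y\iota(h))\gg1$. So $b_n(g)\ll Q$ on $\cE^+$, by \eqref{eqn:minima}.

Suppose next that $n<n'\le n+2$. Then $m=n$, and $b_1(g)\gg N^{1/n'}Q^{-\delta}$ on $\cE^+$. Consequently,
\[
b_{n-1}(g)^2\ll\frac N{b_1(g)^{n-2}}\ll N^{\frac{n'-n+2}{n'}}Q^{O(\delta)}\ll Q^{2+O(\delta)}.
\]
This proves the claim.

It follows that $\kappa\ll Q^{n+1+O(\delta)}$ on $\cE^+$. By Proposition \ref{prop:key}, the integral of $|\Psi^{(m)}|^2$ over $P_m(F)\backslash\cE$ is $\ll Q^{n+1+O(\delta)}$. By Lemma \ref{lem:pairing} and \eqref{eqn:Li}, the integral of $|\Psi'^{(m)}|^2$ is $\ll NQ^\delta$. The Cauchy--Schwarz inequality gives \eqref{eqn:I}.

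Finally, put $\sigma_1=\frac12+2\delta$ and $V(x)=c\int_x^\infty w(z)z^{\sigma_1-1}dz$, where $c$ is chosen so that $V=1$ near $0$. Then
\[
A_\pi(\sigma_1+iy)=c\int_0^HI_{\pi\otimes|\det|^{iy}}(N)\,N^{-\sigma_1-1}\,dN.
\]
The twisted representations form a separated set with conductors $\ll Q\cL^{nd}$. The proposition follows from \eqref{eqn:I} and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
We may omit $\pi=\tilde\pi'$. In the half-plane $\re(s)>0$, the zeros of the function $E(s)$ in Lemma \ref{lem:flat} and the poles of the gamma factors of $L(s,\pi\times\pi')$ lie on at most $J$ vertical lines, where $J$ is independent of $\pi$. So for each $\pi$ there is $\delta\in\{\epsilon,2\epsilon,\dots,(J+1)\epsilon\}$ such that the line $\re(s)=\frac12+\delta$ is at distance at least $\epsilon/2$ from all of them.

On this line, $L(s,\pi\times\pi')\ll|L^\flat(s,\pi\times\pi')|$. By the functional equation, we also have $L(1-\bar s,\pi\times\pi')\ll(Q(1+|s|))^{O(\delta)}|L(s,\pi\times\pi')|$ there. Cauchy's formula with the kernel $e^{(s-1/2)^2}/(s-\frac12)$ now gives
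\[
L(\tfrac12,\pi\times\pi')\ll1+Q^{O(\delta)}\max_{|t|\le\cL}|L^\flat(\tfrac12+\delta+it,\pi\times\pi')|.
\]
Apply Lemma \ref{lem:AFE} and Proposition \ref{prop:moment} for each of the $J+1$ values of $\delta$, and rescale $\epsilon$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:main2}}\label{sec:zeros}

Put $u=2\sigma-1\in[0,1]$, so that $4\sigma(1-\sigma)=1-u^2$. We begin by finding the lengths at which the large sieve is most effective.

\begin{lemma}\label{lem:optimize}
If $N=Q^{2nu+1+z}$, then $\Delta(N)N^{-u}\le Q^{(n+1)(1-u^2)+z^2/(4n)}$. If $|z|\le1$, then the term $z^2/(4n)$ may be omitted.
\end{lemma}

\begin{proof}
Write $j=nu+e$ in \eqref{eqn:Delta}. The exponent of $Q$ in the $j$-th term of $\Delta(N)N^{-u}$ is
\[
(n+1)(1-u^2)-u(1-u)+\frac{ez-e^2}n.
\]
The first claim follows from $ez-e^2\le z^2/4$. If $|z|\le1$, then $ez-e^2\le|e|(1-|e|)\le\vartheta(1-\vartheta)$, where $\vartheta$ is the fractional part of $nu$. This suffices if $\vartheta=0$. Otherwise $nu\ge\vartheta$ and $n-nu\ge1-\vartheta$. The function $xy/(x+y)$ increases in each variable, so $\vartheta(1-\vartheta)\le nu(1-u)$.
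\end{proof}

\subsection{Detecting zeros}

We use Montgomery's zero detection method \cite[Chapter 12]{Montgomery} with a short mollifier. Each $L(s,\pi\times\pi')$ has $O(\log(Q_TC(\pi')))$ zeros with $\beta\ge\frac12$ and $\gamma$ in a given unit subinterval of $[-T,T]$. For each $\pi$, select a maximal $1$-spaced set of ordinates $\gamma$ of the zeros being counted, and form the twists $\pi\otimes|\det|^{i\gamma}$.

From now on, $Q$ denotes a suitable constant multiple of $Q_T$, and we use the notation \eqref{eqn:params}. It suffices to bound the size of a separated set $\cA\subseteq\kA_n$ such that each $\pi\in\cA$ has $C(\pi)\le Q$ and $L^\flat(\beta_\pi,\pi\times\pi')=0$ for some $\beta_\pi\in[\sigma,1]$. After removing $O(\cL)$ members, we may assume that there are no poles with $|\im(s)|\le2\cL$. We may also assume that $\sigma\ge\frac12+2\delta$, since otherwise the bound $|\cA|\ll Q^{n+1+\delta}$ is enough.

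Let $1\le Y\le Z^{O(1)}$, and write
\[
M_\pi(s)=\sum_{\N\kn\le Z^\delta}\frac{\mu^\flat_{\pi\times\pi'}(\kn)}{\N\kn^s},\qquad L^\flat(s,\pi\times\pi')M_\pi(s)=1+\sum_{\N\kn>Z^\delta}\frac{a_\pi(\kn)}{\N\kn^s}.
\]
By Mellin inversion and a contour shift,
\[
e^{-1/Y}+\sum_{\N\kn>Z^\delta}\frac{a_\pi(\kn)e^{-\N\kn/Y}}{\N\kn^{\beta_\pi}}=\frac1{2\pi i}\int_{\frac12+\delta-i\cL}^{\frac12+\delta+i\cL}L^\flat(s,\pi\times\pi')M_\pi(s)\Gamma(s-\beta_\pi)Y^{s-\beta_\pi}ds+o(1).
\]
Here the zero cancels the pole at $s=\beta_\pi$. The decay of $\Gamma$ disposes of the tails and of any pole of $L^\flat$. The terms with $\N\kn>YZ^\delta$ are negligible, and $M_\pi(s)\ll Z^{2\delta}$. By Lemma \ref{lem:AFE}, each $\pi\in\cA$ therefore lies in one of the following sets.
\begin{itemize}
\item For one of $O(\log Z)$ dyadic values $M\in[Z^\delta,YZ^\delta]$, the set $\cA_M$ of those $\pi$ with $|F_\pi(\beta_\pi-\frac12)|\gg M^{u/2}/\log Z$, where
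\[
F_\pi(z)=\sum_{M<\N\kn\le2M}\frac{a_\pi(\kn)e^{-\N\kn/Y}}{\sqrt{\N\kn}}\Big(\frac M{\N\kn}\Big)^z.
\]
\item The set $\cA^*$ of those $\pi$ with
\[
Y^{u/2}\ll Z^{O(\delta)}\Big(1+\int_{-2\cL}^{2\cL}|A_\pi(\tfrac12+2\delta+iy)|\,dy\Big).
\]
\end{itemize}

Let $0\le k\ll1/\delta$ be an integer. Cauchy's formula gives $|F_\pi(\beta_\pi-\frac12)|^{2k}\ll\int_{|z|=1}|F_\pi(z)|^{2k}|dz|$. Applying Corollary \ref{cor:MVT} to $F_\pi(z)^k$, or Theorem \ref{thm:sieve} when $k=0$, we obtain
\begin{equation}\label{eqn:classI}
|\cA_M|\ll Z^\delta\Delta(M^k)M^{-ku}.
\end{equation}
For $1\le k\le n$, H\"older's inequality gives
\begin{equation}\label{eqn:classII}
|\cA^*|\ll Z^{O(\delta)}Y^{-ku}\Big(Q^{n+1}+\max_{|y|\le2\cL}\sum_{\pi\in\cA}|A_\pi(\tfrac12+2\delta+iy)|^{2k}\Big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Take $Y=\max\{Q^2,HZ^{-\delta}\}$. Since $\Delta(N)/N$ is nonincreasing, Lemma \ref{lem:optimize} shows that
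\begin{equation}\label{eqn:window}
\Delta(N)N^{-u}\le Z^\delta Q^{(n+1)(1-u^2)}(Y/Q^2)^{1-u}\qquad\text{if }Q^{2nu}\le N\le Q^{2nu}YZ^\delta.
\end{equation}
In \eqref{eqn:classI}, choose the least $k$ with $M^k\ge Q^{2nu}$. Then $M^k$ lies in the range of \eqref{eqn:window}.

In \eqref{eqn:classII}, choose the least $k$ with $Y^k\ge Q^{2nu}$, so that $1\le k\le n$. The polynomial $A_\pi$ has length $\ll YZ^\delta$. Corollary \ref{cor:MVT} therefore gives $|\cA^*|\ll Z^{O(\delta)}\Delta(Y^k)Y^{-ku}$, and $Y^k$ also lies in the range of \eqref{eqn:window}. We conclude that
\[
|\cA|\ll Z^{O(\delta)}Q^{4\sigma(1-\sigma)(n+1)}\max\{1,Q^{n'-4}C(\pi')^n\}^{1-\sigma}.
\]
The theorem follows on taking $\delta$ small in terms of $\epsilon$.\qed

\subsection{Proof of Theorem \ref{thm:main2}}

Now $Z\asymp Q$. Choose $V$ as in Proposition \ref{prop:moment}, and write $Y=Q^y$. By \eqref{eqn:classII} with $k=1$,
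\[
|\cA^*|\ll Q^{n+1-uy+O(\delta)}.
\]

First take $y=1$. Each $M$ has a power $M^k\in[Q,Q^2]$, and $\Delta(M^k)=Q^{n+1}$. So \eqref{eqn:classI} gives $|\cA_M|\ll Q^{n+1-u+O(\delta)}$, and hence $|\cA|\ll Q^{n+1-u+O(\delta)}$.

Next take $y=\frac9{10}(n+1)u$. For each $M$, choose $k\ge0$ so that $M^k=Q^{2nu+1+z}$ with $|z|\le y/2+O(\delta)$. Since $n\ge2$, we have $y^2/(16n)\le\frac1{10}(n+1)u^2$. Lemma \ref{lem:optimize} and \eqref{eqn:classI} give
\[
|\cA_M|\ll Q^{n+1-\frac9{10}(n+1)u^2+O(\delta)}.
\]
The same bound holds for $|\cA^*|$. The better of the two choices of $y$ proves the theorem.\qed

\section{A lower bound for the large sieve constant}\label{sec:lower}

We finish by showing that the term $j=1$ in \eqref{eqn:Delta} cannot be removed. The obstruction comes from root numbers. It is related to the failure of orthogonality that Iwaniec and Li \cite{IL} found for $\Gamma_1(q)$.

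\begin{proposition}\label{prop:lower}
Let $F=\Q$ and $n\ge2$. Fix $0<\vartheta\le1$, and put $N=Q^{2+n\vartheta}$. Let $\Delta^*$ be the least number such that
\[
\sum_{\pi\in\kF_n(Q)}\Big|\sum_{\N\bn\le N}a(\bn)s_{\bn}(\pi)\Big|^2\le\Delta^*\sum_{\N\bn\le N}|a(\bn)|^2
\]
for all $a(\bn)$. Then $\Delta^*\gg_{\vartheta,\epsilon}Q^{n+1-\epsilon}(N/Q^2)^{1/n}$.
\end{proposition}

At $N=Q^{n+1}$, this exceeds $N+Q^{n+1}$ by a factor of about $Q^{1-1/n}$. For $n=2$, it matches Theorem \ref{thm:sieve} throughout the intermediate range $Q^2\le N\le Q^4$.

\begin{proof}
By \cite{BM} and Theorem \ref{thm:sieve}, there are $\gg Q^{n+1}$ representations $\pi\in\kF_n(Q)$ that are spherical at infinity and have $C(\pi)\ge Q^{1-\epsilon}$. Each is ramified at $O(1)$ primes $p\asymp Q^{\vartheta-\epsilon}$. So we can choose such a prime $p$ at which at least half of them are unramified. We keep only these $\pi$.

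Let $\mathcal T\subseteq\kF_2$ correspond to the newforms of weight $12$, level $p$, and trivial character. Then $|\mathcal T|\asymp p$, and $C(\tau)\asymp p$ for $\tau\in\mathcal T$. The conductors of $\pi$ and $\tau$ are coprime, so $L(s,\pi\times\tau)=L^\flat(s,\pi\times\tau)$. Since $\tau$ has trivial central character and fixed weight and level, the formula for unramified twists of local root numbers gives
\[
L(1-s,\tilde\pi\times\tau)=\omega_\pi\omega_\tau\gamma_\pi(s)L(s,\pi\times\tau).
\]
Here $\omega_\tau=\pm1$ is the $n$-th power of the root number of $\tau_p$, and $|\omega_\pi|=1$. Neither $\omega_\pi$ nor $\gamma_\pi$ depends on $\tau$. In any strip $0\le\re(s)\le A$, the function $\gamma_\pi$ is holomorphic, and it is bounded by $(C(\pi)^2p^n)^{\re(s)-1/2}$ times a polynomial in $|s|$. Note that $NQ^{-O(\epsilon)}\ll C(\pi)^2p^n\ll NQ^{-\epsilon}$.

Choose $\Phi\in C_c^\infty((\frac12,2))$ with $\Phi(1)=1$, and let $\widehat\Phi$ be its Mellin transform. Then
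\[
1=\frac1{2\pi i}\int_{(-2)}L(1-s,\tilde\pi\times\tau)\widehat\Phi(1-s)\,ds=\frac{\omega_\pi\omega_\tau}{2\pi i}\int_{(A)}\gamma_\pi(s)L(s,\pi\times\tau)\widehat\Phi(1-s)\,ds.
\]
For large $A$, the terms of the Dirichlet series beyond $N$ contribute $o(1)$. Move the remaining terms to $\re(s)=0$, multiply by $\omega_\tau$, and sum over $\tau\in\mathcal T$. With $a(\bn)=\sum_\tau\omega_\tau s_{\bn}(\tau)$, we obtain
\[
p\ll\frac{Q^{O(\epsilon)}}{\sqrt N}\int_\R\Big|\sum_{\N\bn\le N}\frac{a(\bn)s_{\bn}(\pi)}{\N\bn^{it}}\Big|\frac{dt}{1+t^2}.
\]
Squaring and summing over $\pi$ gives $Q^{n+1}p^2\ll Q^{O(\epsilon)}N^{-1}\Delta^*\sum_{\N\bn\le N}|a(\bn)|^2$. Since $N\gg p^4$, the dual form of Theorem \ref{thm:sieve} for $\mathcal T$ bounds the last sum by $O(N^{1+\epsilon}p)$. Hence $\Delta^*\gg Q^{n+1+\vartheta-O(\epsilon)}$.
\end{proof}

\end{document}
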